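\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbf A}
\newcommand{\D}{\mathbf D}
\newcommand{\T}{\mathbf T}
\newcommand{\V}{\mathbf V}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\p}{\mathfrak p}
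\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cores}{cores}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{M}}

\begin{document}

\title[Dihedral points on genus one curves]{Dihedral points on genus one curves\\ and Iwasawa theory of Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\c Ciperiani and Wiles proved that a genus one curve over $\Q$ with points everywhere locally and semistable Jacobian has a point over a solvable number field. We show that the field can be taken to be dihedral, that is, cyclic over a quadratic field and with the usual dihedral action, and that this holds for every Jacobian without complex multiplication. Nothing is assumed about the rank, the reduction type or the period, and finiteness of the Tate--Shafarevich group is not used. The main step recovers Kolyvagin-type derivative classes at any number of auxiliary primes from Heegner points over a single cyclic extension.
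\end{abstract}

\maketitle

\section{Introduction}

The Galois groups of the fields over which a curve of genus one acquires a point have been studied by Lang and Tate over local fields (\cite{LT}), and by Clark (\cite{Cl}) and \c Ciperiani and Wiles (\cite{CW}) over $\Q$. Clark found genus one curves over $\Q$ with no abelian point. He also recorded Mazur's suggestion that metabelian points should always exist, and Jetchev's question whether a genus one curve over a number field with points everywhere locally has an abelian point (\cite[\S4]{Cl}). \c Ciperiani and Wiles proved that a genus one curve over $\Q$ with points everywhere locally and semistable Jacobian has a solvable point.

Such points come from Kolyvagin's derivative classes (\cite{Ko}). A class that involves $r$ auxiliary primes is split, by construction, by a ring class field whose Galois group needs at least $r$ generators, and the number of primes required grows with the Selmer group. In this paper we show that a cyclic extension is always enough.

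Let $E$ be an elliptic curve over $\Q$ of conductor $N$, without complex multiplication. The genus one curves with Jacobian $E$ that have points over all completions of $\Q$ are represented by the elements of $\Sha(E/\Q)$. A field $L$ \emph{splits} such an element if the curve has an $L$-rational point. The following theorem is proved in \S\ref{proof-subsec}.

\begin{theorem}\label{main}
Let $\mathcal C$ be a finite subgroup of $\Sha(E/\Q)$. Let $K\neq\Q(\sqrt{-1}),\Q(\sqrt{-3})$ be an imaginary quadratic field in which all primes dividing $N\cdot\#\mathcal C$ split. Then there is a cyclic extension $L/K$, contained in a ring class field of $K$, that splits every element of $\mathcal C$. Every prime factor of $[L:K]$ divides $\#\mathcal C$.
\end{theorem}

Such a field $L$ is Galois over $\Q$ with dihedral group, so we obtain

\begin{corollary}\label{cor}
Every curve of genus one over $\Q$ that has points everywhere locally, and whose Jacobian has no complex multiplication, has a point over a dihedral extension of $\Q$.
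\end{corollary}

For these curves this is a strong form of Mazur's suggestion, and over $K$ it answers Jetchev's question with ``cyclic'' in place of ``abelian''. The local hypothesis cannot be dropped (Remark \ref{sharp}). We expect the hypothesis on complex multiplication to be unnecessary (Conjecture \ref{conj}), but our proof needs it.

We work one prime $p$ at a time, over the Iwasawa algebra $\Lambda=\Z_p[[\gamma-1]]$ of the anticyclotomic $\Z_p$-extension $K_\infty/K$. The field $L$ agrees with $K_\infty$ in its lower layers, and an auxiliary prime $\ell_i$ starts to ramify in it above layer $j_i$. The ramification at the $\ell_i$ of the Kummer classes over $L$ is governed by a polynomial in the Euler factors $x_i=a_{\ell_i}$ and the elements $u_i=\gamma^{p^{j_i}}-1$. Its coefficients play the role of Kolyvagin's classes. Over the full ring class field the $u_i$ would be independent variables, whereas here they all lie in $\Lambda$. However, $\Lambda$ has dimension two. If the pairs $(x_i,u_i)$ are regular sequences of rapidly increasing depth, then the monomials that occur are linearly independent to any prescribed precision (Lemma \ref{monomials}), and every coefficient can be recovered from points over $L$.

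The other ingredients are adapted from earlier work. The idea of reaching unramified classes by constructing enough ramified ones is that of \cite{CW}, and the use of Kolyvagin's method over $\Lambda$ goes back to Bertolini (\cite{Be}) and Howard (\cite{Ho}). The non-triviality of our points rests on theorems of Cornut--Vatsal (\cite{CV}) and Nekov\'a\v r (\cite{Ne}). We transfer it from $K_\infty$ to $L$ with a measure of the kind introduced by Bertolini--Darmon--Prasanna (\cite{BDP}), constructed as in \cite{CH}. Tame variation of measures is also used to propagate non-vanishing by Kriz and Nordentoft (\cite{KN}).

Part of the theorem of \cite{CW} has recently been recovered by Kim (\cite{Ki}) from Kolyvagin's conjecture, with more information on the solvable extension. His work concerns semistable curves and good primes $p\geq5$ with $E[p]$ irreducible.

\section{Galois cohomology in the anticyclotomic tower}

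In this section we fix notation and collect the global and local facts that we need. Until \S\ref{proof-subsec}, $p$ is any prime (possibly $2$), and $K$ is an imaginary quadratic field with $\cO_K^\times=\{\pm1\}$ in which all primes dividing $Np$ split.

\subsection{$\Lambda$-adic representations}

Fix embeddings of $\bar\Q$ into $\C$ and $\C_p$. They determine a complex conjugation $\tau$ and a prime $\p$ of $K$ above $p$. Let $h_K$ be the class number of $K$, let $p^e$ be its $p$-part, and write $\p^{h_K}=(\pi)$. Let $K[m]$ be the ring class field of conductor $m$ and let $S$ be the set of primes of $K$ dividing $Np$. For a finite set $\Sigma\supset S$, let $K_\Sigma$ be the maximal extension of $K$ unramified outside $\Sigma$ and put $G_\Sigma:=\Gal(K_\Sigma/K)$.

Let $\kappa:G_K\twoheadrightarrow\Z_p$ cut out $K_\infty$. The primes in $S$ are finitely decomposed in $K_\infty$, and those above $p$ ramify. Let $\m$ be the maximal ideal of $\Lambda=\Z_p[[\gamma-1]]$ and let $\ord$ be the $\m$-adic order, which is additive on products. Put
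\[ \omega_k:=\gamma^{p^k}-1\in\m^{k+1},\qquad\Phi_k:=\omega_k/\omega_{k-1},\qquad\D:=\Hom_{\rm cont}(\Lambda,\Q_p/\Z_p), \]
with $(x\varphi)(y)=\varphi(xy)$ for $x,y\in\Lambda$ and $\varphi\in\D$. The $\Lambda$-module $\D$ is injective, $\End(\D)=\Lambda$, and $\End(\D[\m^a])=\Lambda/\m^a$.

Let $\rho$ be the representation of $G_\Q$ on $T:=T_pE$, and put $V:=T\otimes\Q_p$ and $A:=V/T$. We fix a basis of $T$ and identify the Weil pairing with the determinant. Let $\sigma\in G_K$ act by $\rho(\sigma)\gamma^{\kappa(\sigma)}$ on
\[ \A:=T\otimes\D,\qquad\T:=T\otimes\Lambda,\qquad\V:=T\otimes\mathrm{Frac}(\Lambda). \]
Then $H^1(K,\A)=H^1(K_\infty,A)$. The Cartier dual $\T^*$ of $\A$ is $T\otimes\Lambda$ with the action $\rho\gamma^{-\kappa}$.

Since $K$ ramifies at a prime not dividing $Np$, there is $\theta\in G_\Q\smallsetminus G_K$ with $\rho(\theta)=1$. Let $\iota$ be the involution of $\Lambda$ inverting $\gamma$. We make $\A$ and $\T^*$ into mutually dual $G_\Q$-modules by letting $\theta$ act through $\iota$. The inclusion $A=\A[\gamma-1]\subset\A$ is then $G_\Q$-equivariant.

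\subsection{An auxiliary field}

Set
\[ \Omega_0:=K_\infty\bigl(\mu_{p^\infty},\pi^{1/p^\infty},\bar\pi^{1/p^\infty}\bigr),\qquad\Omega:=\Omega_0(A),\qquad\cG:=\Gal(\Omega/K). \]
Both fields are Galois over $\Q$ and contained in $K_S$, and $\cG$ is a $p$-adic Lie group.

\begin{lemma}\label{image}
\begin{enumerate}
\item If $\cN\subset G_K$ is an open subgroup, then $\rho(\cN\cap G_{\Omega_0})$ contains an open subgroup of $\SL_2(\Z_p)$.
\item There is $\sigma\in G_K$ with $\rho(\sigma)=1$ and $\kappa(\sigma)\neq0$.
\item The representation $\V$ and its conjugate by $\tau$ are absolutely irreducible and are not isomorphic.
\item $H^1(\cG,\T)=H^1(\cG,\T^*)=0$. The group $H^2(\cG,\T^*)$ is finite, and $\theta$ acts on it as $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\rho$ has open image (\cite{Se}) and $\Omega_0/K$ is metabelian. Conjugation by $\theta$ is trivial on $\Gal(K(A)/K)$ and inverts $\Gal(K_\infty/K)$, which gives (2). Part (3) follows from (1) and a comparison of determinants.

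For (4), put $\cH:=\Gal(\Omega/K_\infty)$. The kernel of $\rho$ on $\cH$ embeds in $\Z_p(1)^2$, so it has no non-zero equivariant homomorphism to $V$. The image of $\rho$ on $\cH$ is open in $\GL_2(\Z_p)$, so it contains a non-trivial scalar. Hence $H^1(\cH,V)=0$, and $H^1(\cH,T)=A^\cH$ is finite.

The module $H^j(\cH,\T^*)=H^j(\cH,T)\otimes\Lambda$ has no $\cG/\cH$-invariants, and $t\mapsto t\otimes1$ identifies $H^j(\cH,T)$ with its coinvariants. By Hochschild--Serre, $H^{j+1}(\cG,\T^*)\simeq H^j(\cH,T)$, and likewise for $\T$. Finally, $\theta$ fixes $A^\cH\otimes1$ and inverts $\cG/\cH$, so it acts as $-1$ on $H^1(\cG/\cH,A^\cH\otimes\Lambda)$.
\end{proof}

\subsection{Local conditions at $p$}\label{local-subsec}

Let $v\,|\,p$, so that $K_v=\Q_p$. Let $\cE_v\subset H^1(K_v,\A)$ be the Kummer image of $\bigoplus_{w|v}E(K_{\infty,w})\otimes\Q_p/\Z_p$, and let $\cF_v$ be its maximal $\Lambda$-divisible submodule.

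If $E$ is potentially supersingular at $p$, put $T^+:=T$. Otherwise let $T^+\subset T$ be the saturated $G_{K_v}$-stable line with potentially unramified quotient. Write $d\in\{1,2\}$ for the rank of $T^+$, and put $T^-:=\Hom(T^+,\Z_p(1))$, which is a quotient of $T$. By a theorem of Coates and Greenberg (\cite[Proposition 4.3]{CG}), $\cE_v$ is the image of $H^1(K_v,T^+\otimes\D)$. Thus $H^1(K_v,\A)$ has corank $2$, the submodule $\cE_v$ has corank $d$, and the annihilator of $\cE_v$ is
\[ U_v:=\ker\bigl(H^1(K_v,\T^*)\longrightarrow H^1(K_v,T^-\otimes\Lambda)\bigr). \]

\begin{lemma}\label{local}
The image of $E(K_v)\otimes\Q_p/\Z_p$ in $\cE_v$ is contained in $\cF_v$.
\end{lemma}

\begin{proof}
This image is divisible by every element of $\Lambda$ prime to $\gamma-1$. It therefore suffices to show that the dual $H^1(K_v,\T^*)/U_v$ of $\cE_v$ has no $(\gamma-1)$-torsion.

The $(\gamma-1)$-torsion of $H^1(K_v,T^-\otimes\Lambda)$ is isomorphic to $H^0(K_v,T^-)$. It vanishes unless $E$ is a Tate curve over $\Q_p$, say with period $q$. In that case it is generated by a class that reduces to $\kappa\in H^1(K_v,\Z_p)$ modulo $\gamma-1$. If a non-zero multiple of this class came from $H^1(K_v,\T^*)$, then the local component $\kappa_v:\Q_p^\times\to\Z_p$ would vanish at $q$. Now $\kappa_v$ is ramified, and it vanishes at $\pi/\bar\pi$ by global reciprocity. A power of $q$ would then be a power of $\pi/\bar\pi$. This is impossible, as $q$ is transcendental (\cite{BDGP}).
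\end{proof}

Choose two $\Lambda$-independent classes in $H^1(K_\p,\T^*)$, the second one in $U_\p$ if $d=1$. Pairing with them defines a $\Lambda$-linear map
\[ \lambda:H^1(K_\p,\A)\longrightarrow\D^2 \]
with cotorsion kernel. We regard $\D^d$ as the first $d$ coordinates of $\D^2$. A submodule of $\D^d$ of corank $d$ is all of $\D^d$, so
\begin{equation}\label{lambda}
\lambda(\cE_\p)=\lambda(\cF_\p)=\D^d.
\end{equation}
We apply $\lambda$ to global classes and cocycles by localizing at $\p$.

\section{Heegner points over cyclic ring class extensions}

Here we define the cyclic extensions that appear in Theorem \ref{main} and show that $E$ has many points over them.

\subsection{Tame perturbations of $\kappa$}

\begin{definition}\label{pert}
A \emph{perturbation of level $M$} consists of distinct primes $\ell_0,\dots,\ell_r$ inert in $K$ and integers $e<j_0\leq\dots\leq j_r<M$, such that $\ell_i\equiv-1\pmod{p^M}$ and $\pi$ is a $p^M$-th power modulo $\ell_i\cO_K$. The empty list is allowed.
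\end{definition}

Given a perturbation, put $\Sigma:=S\cup\{\ell_0,\dots,\ell_r\}$. Choose a place of $\bar\Q$ above each $\ell_i$. At this place choose an arithmetic Frobenius $\Fr_i\in G_\Q$ and a lift $t_i$ of a generator of tame inertia.

Take a surjection $(\cO_K/\ell_i)^\times/(\Z/\ell_i)^\times\to\Z/p^M$, and send an ideal $\mathfrak a$ to the image of a generator of $\mathfrak a^{h_K}$. This gives a character of $\Gal(K[\ell_i]/K)$ that vanishes at $\p$ and $\bar\p$ and maps inertia onto $p^e\Z/p^M$. Multiplying it by $p^{j_i-e}$ and a unit, we get a character $\psi_i$ with $\psi_i(t_i)=p^{j_i}$. Define
\[ \psi:=\kappa+\psi_0+\dots+\psi_r:G_K\twoheadrightarrow\Z/p^M, \]
and let $L$ be the field cut out by $\psi$. It is cyclic over $K$ and lies in a ring class field. In particular $\psi(\Fr_i^2)=0$.

Let $\A_\psi$ be $T\otimes\D[\omega_M]$ with the action $\rho\gamma^\psi$. It is the $p$-primary torsion of the Weil restriction $\mathrm{Res}_{L/K}E$. We have $H^1(K,\A_\psi)=H^1(L,A)$, and $A\subset\A_\psi$ induces restriction from $K$ to $L$. We shall use two identifications:
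\begin{equation}\label{ident}
\A_\psi=\A[\omega_M]\ \text{ over $K_v$ for }v\,|\,p,\qquad\A_\psi[\m^a]=\A[\m^a]\ \text{ over $K$ for }a\leq j_0-e.
\end{equation}

For an interval of integers $J\subset[1,M]$ put $\Phi_J:=\prod_{k\in J}\Phi_k$. Then $\A_\psi[\Phi_J]$ is the $p$-primary torsion of an abelian subvariety $E_J$ of $\mathrm{Res}_{L/K}E$. Over $K_\p$ this variety depends only on $J$. We call a class in $H^1(K,\A_\psi[\Phi_J])$, $H^1(K,\A_\psi)$ or $H^1(K,\A)$ \emph{Kummer} if it comes from $E_J(K)$, $E(L)$ or $E(K_\infty)$, respectively, tensored with $\Q_p/\Z_p$.

\subsection{A measure interpolating logarithms of Heegner points}

Let $\wp:X_0(N)\to E$ be a modular parametrization with $\wp(\infty)=0$. Write $N=N'p^\delta$ with $p\nmid N'$, and choose an ideal $\mathfrak n$ with $\cO_K/\mathfrak n\simeq\Z/N'$. Put $W:=W(\bar{\mathbb F}_p)$ and fix compatible primitive $p^n$-th roots of unity $\zeta_n$.

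Let $m$ be a squarefree product of inert primes. The elliptic curve $\C/(\Z+m\cO_K)$ has a model over $W$, which is the canonical lift of its ordinary reduction. Consider the universal deformation of this reduction over $W[[t-1]]$, where $t$ is a Serre--Tate coordinate (\cite{Ka}). An isogeny of degree prime to $p$ identifies deformation spaces, and we choose the coordinates compatibly with the natural isogenies to $\C/\cO_K$. Give the deformation the $\Gamma_0(N)$-structure formed by the lift of the $\mathfrak n$-torsion and by $\mu_{p^\delta}$.

The fibre at $t=\zeta_n$ has complex multiplication by the order of conductor $mp^n$, and defines a point of $X_0(N)(K[mp^n])$. Let $y_{m,n}$ be its image under $\wp$. If $\ell\nmid m$ is inert, then the trace of $y_{m\ell,n}$ to $K[mp^n]$ is $a_\ell y_{m,n}$, where $a_\ell$ is the trace of Frobenius on $T$.

For a character $\chi$ of $\Gal(K[p^n]/K)$ put $y_\chi:=\sum_\sigma\sigma y_{1,n}\otimes\chi(\sigma)\in E(K[p^n])\otimes\bar\Q$.

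\begin{theorem}[Cornut--Vatsal, Nekov\'a\v r]\label{CVN}
\begin{enumerate}
\item For all large $n$ there is a character $\chi$ of $\Gal(K_\infty/K)$ of conductor $p^n$ with $y_\chi\neq0$.
\item If $y_\chi\neq0$, then the eigenspace of $E(K[p^n])\otimes\bar\Q$ containing $y_\chi$ has dimension one, and the corresponding part of $\Sha(E/K[p^n])$ is finite.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorems 1.10 and 4.1]{CV} with trivial tame character. It applies to the CM points called \emph{good} there. Our points are good: if $\delta>0$, the source and target of the cyclic $N$-isogeny have the different conductors $p^n$ and $p^{n-\delta}$. Part (2) is \cite[Theorem 3.2]{Ne}.

Let $\log:E(\C_p)\to\C_p$ be the logarithm attached to a N\'eron differential.

\begin{proposition}\label{measure}
There is $\cL_m\in W[[\Gal(K[mp^\infty]/K)]]$ with the following property. If $\chi$ is a character of finite order whose conductor has $p$-part $p^n$, with $n\geq2$, then
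\begin{equation}\label{interp}
\sum_{\sigma\in\Gal(K[mp^n]/K)}\chi(\sigma)\log(\sigma y_{m,n})=\mathfrak g(\chi)\chi(\cL_m).
\end{equation}
Here $\mathfrak g(\chi)\neq0$ depends only on the restriction of $\chi$ to inertia at $\p$. The image $\cL$ of $\cL_1$ in $W[[\gamma-1]]$ under $\sigma\mapsto\gamma^{\kappa(\sigma)}$ is non-zero, and the image of $\cL_m$ is $\cL\prod_{\ell|m}a_\ell$.
\end{proposition}

\begin{proof}
Our family maps $\mathrm{Spec}\,W[[t-1]]$ to the smooth locus of $X_0(N)_{/\Z_p}$, because its closed point is an ordinary point on the reduced component through $\infty$ (\cite[Chapter 13]{KM}). On the smooth locus $\wp$ extends to the N\'eron model. Hence $\log\circ\wp$ is given on the open unit disc by a series $F(t)$ with $tF'(t)\in W[[t-1]]$. Write $tF'(t)=\int_{\Z_p}t^xd\mu(x)$ with a $W$-valued measure $\mu$, and put
\[ F^\flat(t):=\int_{\Z_p^\times}x^{-1}t^xd\mu(x). \]
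The differential of $F-F^\flat$ is invariant under $t\mapsto\zeta_1t$, so $F-F^\flat$ is invariant too.

The cyclotomic character identifies the inertia group $\Gal(K[mp^\infty]/K[m])$ at $\p$ with $\Z_p^\times$. Let $\sigma_x$ correspond to $x$. With $\mathfrak g(\chi):=\sum_s\chi(\sigma_s)\zeta_n^s$, the sums running over $s\in(\Z/p^n)^\times$, we get
\[ \sum_s\chi(\sigma_s)\log(\sigma_sy_{m,n})=\sum_s\chi(\sigma_s)F^\flat(\zeta_n^s)=\mathfrak g(\chi)\int_{\Z_p^\times}\chi(\sigma_x)^{-1}x^{-1}d\mu(x). \]
Let $\mathfrak b$ run through ideals prime to $mNp$ whose Artin symbols $\sigma_{\mathfrak b}$ represent $\Gal(K[m]/K)$. The element $\sigma_{\mathfrak b}$ acts on our CM points through the $\mathfrak b$-isogeny. Transporting $t$ along this isogeny gives a measure $\mu_{\mathfrak b}$, independent of $n$, for which the same formula holds with $\sigma_{\mathfrak b}y_{m,n}$. So \eqref{interp} holds with
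\[ \cL_m:=\sum_{\mathfrak b}\sigma_{\mathfrak b}\int_{\Z_p^\times}\sigma_x^{-1}x^{-1}d\mu_{\mathfrak b}(x). \]
The formula for the image of $\cL_m$ follows from \eqref{interp} and the trace relation.

Finally, take $\chi$ as in Theorem \ref{CVN}(1). The projection of $y_{1,n}$ to the rational isotypic component of $E(K[p^n])\otimes\Q$ attached to $\chi$ is non-zero, so its logarithm is non-zero. Hence the left side of \eqref{interp} is non-zero for some conjugate of $\chi$, and $\cL\neq0$.
\end{proof}

\subsection{Localization of global points}

\begin{proposition}\label{supply}
Fix $b,n\geq0$ and $j_0\leq\dots\leq j_r$ with $j_0-e>n+\ord\cL$. The following holds for all large $M$. For every perturbation of level $M$ with these $j_i$ and with $v_p(\prod_ia_{\ell_i})=n$, there is an interval $J\subset(j_r,M]$ such that every element of $\D^d[\m^b]$ is the image under $\lambda$ of a Kummer class in $H^1(K,\A_\psi[\Phi_J])$. The same holds for the empty perturbation, with $J\subset[1,M]$.
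\end{proposition}

\begin{proof}
For every $k\geq1$ we have $\cF_\p=\omega_{k-1}\cF_\p\subset\omega_{k-1}\cE_\p$. The last group lies in the increasing union, over $k'$, of the images of $E_{[k,k']}(K_\p)\otimes\Q_p/\Z_p$. Put $n':=n+\ord\cL$. By \eqref{lambda} we can choose $n'+1$ disjoint intervals $J$ beyond $j_r$ such that $\lambda(E_J(K_\p)\otimes\Q_p/\Z_p)$ contains the finite group $\D^d[\m^b]$. We take them so far out that the characters of $\Gal(K_\infty/K)$ of order $p^k$, for $k\in J$, have conductor divisible by $p^2$. Let $M$ lie beyond all of them.

Put $m:=\prod\ell_i$, and let $\cL_\psi\in W[[\gamma-1]]$ lift the image of $\cL_m$ under $\sigma\mapsto\gamma^{\psi(\sigma)}$. It is congruent to $\cL\prod a_{\ell_i}$ modulo $\omega_{j_0-e}$, so $\ord\cL_\psi=n'$. At most $n'$ of the irreducible elements $\Phi_k$ divide it. One of our intervals $J$ therefore contains no such $k$.

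For $k\in J$, formula \eqref{interp} gives a point of $E(L)$ with non-zero image in the $\Phi_k$-component of $E(L\otimes_KK_\p)\hat\otimes\Q_p$. This component has dimension one over the field $\Q_p\otimes\Lambda/\Phi_k$. Hence $E_J(K)\otimes\Q_p/\Z_p\to E_J(K_\p)\otimes\Q_p/\Z_p$ is surjective.
\end{proof}

The argument for the next lemma is standard (cf. \cite{Sk}).

\begin{lemma}\label{cotorsion}
The kernel of $\lambda$ on $H^1(G_S,\A)$ is $\Lambda$-cotorsion.
\end{lemma}

\begin{proof}
Let $k$ be large and let $V_k$ be the rational Tate module of $E_{\{k\}}$ for the empty perturbation. By Proposition \ref{measure} and Theorem \ref{CVN}(2), the Selmer group $H^1_f(K,V_k)$ maps isomorphically onto $H^1_f(K_\p,V_k)$. By complex conjugation the same holds at $\bar\p$. Also $H^1(K_v,V_k)=0$ for $v\nmid p$. By global reciprocity, a class in $H^1(G_S,V_k)$ that vanishes at $\p$ is orthogonal to $H^1_f(K_{\bar\p},V_k)$. It is therefore a Selmer class, and hence is zero.

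Thus localization at $\p$ has finite kernel on $H^1(G_S,\A[\Phi_k])$. This group surjects onto $H^1(G_S,\A)[\Phi_k]$, and $H^0(K_\p,\A)/\Phi_k$ is finite for large $k$. So the kernel of localization at $\p$ on $H^1(G_S,\A)$ has finite $\Phi_k$-torsion, and is cotorsion. The kernel of $\lambda$ on $H^1(K_\p,\A)$ is cotorsion as well.
\end{proof}

\section{Divisibility of Selmer classes}

We now show that a Selmer class over $\Q$ becomes divisible by any given non-zero element of $\Lambda$ once we allow ramification at suitable inert primes. The number of these primes will not depend on the element.

\subsection{A $\Lambda$-adic cocycle}\label{cocycle-subsec}

Fix $g_0$ in the commutator subgroup of $G_K$ with $\det(\rho(g_0)-1)\neq0$. Call a cocycle $z$ \emph{normalized} if $z(g_0)=0$. Since $g_0-1$ is surjective on $\A$, $\A_\psi$ and $\A_\psi[\Phi_J]$, every class with these coefficients has a normalized representative.

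Let $Y$ be the module of normalized cocycles $z:G_S\to\A$ with $\lambda(z)=0$. The normalized coboundaries are killed by $\det(\rho(g_0)-1)$, so $Y$ is cotorsion by Lemma \ref{cotorsion}. Fix a non-zero element $f$ of the Fitting ideal of the Pontryagin dual of $Y$. Then $fY=0$.

Let $\varphi\in\D^d$. By Proposition \ref{supply} for the empty perturbation, there is a normalized cocycle $z:G_S\to\A$ with Kummer class and $\lambda(z)=\varphi$. The cocycle $fz$ depends only on $\varphi$, and does so $\Lambda$-linearly. It therefore has the form $\sigma\mapsto\bs(\sigma)\varphi$ for a continuous cocycle
\[ \bs:G_S\longrightarrow\T^d=\Mat_{2\times d}(\Lambda). \]
By construction $\bs\varphi$ is normalized, its class is Kummer, and $\lambda(\bs\varphi)=f\varphi$. For $\eta\in G_\Omega$ put
\[ \beta(\eta):=\bs\bigl((\tau\eta)^2\bigr)=\bs(\tau\eta\tau)+\bs(\eta). \]

\subsection{Choice of Frobenius elements}

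\begin{lemma}\label{eta}
There are $\eta_0,\dots,\eta_r\in G_\Omega$, with $r\geq0$, such that:
\begin{enumerate}
\item each matrix $\beta_i:=\beta(\eta_i)$ has rank $d$;
\item for every non-zero $D\in\Lambda$, a class in $H^1(G_S,\T^*/D)$ that vanishes at all $(\tau\eta_i)^2$ lies in $H^1(\cG,\T^*/D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak X$ be the Galois group of the maximal abelian pro-$p$ extension of $\Omega$ in $K_S$. Since $\Omega/K$ is a $p$-adic Lie extension, $\mathfrak X$ is finitely generated over the noetherian ring $\Z_p[[\cG]]$. The submodule generated by all $(\tau\eta)^2$ is thus generated by finitely many $(\tau\eta_i)^2$. By Nakayama's lemma, this remains true if the $\eta_i$ are moved within cosets of a small open subgroup of $G_\Omega$.

Let $\xi$ be a class as in (2). Its restriction to $G_\Omega$ is an equivariant homomorphism, so $\xi(\tau\eta\tau)=-\xi(\eta)$ for all $\eta\in G_\Omega$. Replacing $\eta$ by $\sigma\eta\sigma^{-1}$ gives $(\sigma-\tau\sigma\tau)\xi(\eta)=0$ for all $\sigma\in G_K$. By Lemma \ref{image}(1) and (2), $\xi(\eta)$ is killed by a power of $p$ and by some $\omega_k$. As $\Lambda/D$ has no non-zero finite submodule, $\xi(\eta)=0$. This proves (2).

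The identity $\lambda(\bs\varphi)=f\varphi$ shows that the columns of $\bs$ are independent in $H^1(G_S,\T)$. By Lemma \ref{image}(4) they remain independent on $G_\Omega$. By Lemma \ref{image}(3), the pairs $(\bs(\eta),\bs(\tau\eta\tau))$ then span $\V^d\oplus\V^d$. So the image under the homomorphism $\beta$ of any coset of an open subgroup of $G_\Omega$ is Zariski dense in $\V^d$. We can therefore arrange (1) as well.
\end{proof}

These elements are fixed from now on. Let $\cN\subset G_S$ be an open subgroup that is normal in $\Gal(K_S/\Q)$. We call distinct inert primes $\ell_0,\dots,\ell_r$ \emph{$\cN$-admissible} if the image of $\Fr_i$ in $\Gal(K_S/\Q)$ lies in $\tau\eta_i\cN$ for each $i$. With $\Sigma=S\cup\{\ell_0,\dots,\ell_r\}$, define
\[ \Sel_\Sigma(a):=\bigl\{c\in H^1(G_\Sigma,\A[\m^a])\ :\ c\text{ maps into }\cE_v\text{ for }v\,|\,p\bigr\}. \]

\subsection{The divisibility theorem}

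\begin{proposition}\label{divisible}
Let $c\in H^1(\Q,E[p^s])$ be a Selmer class and let $D\in\Lambda$ be non-zero. There are $a\geq s$ and $\cN$ such that, for all sufficiently large $\cN$-admissible primes $\ell_0,\dots,\ell_r$, the image of $c$ in $H^1(G_\Sigma,\A[\m^a])$ lies in $D\cdot\Sel_\Sigma(a)$.
\end{proposition}

\begin{proof}
Replacing $D$ by $DD^\iota$, we may assume that $D$ commutes with $G_\Q$. Put $P:=\A[D]$ and $P_a:=P[\m^a]$. Their Cartier duals are $P^*=\T^*/D$ and $P_a^*=P^*/\m^a$.

Since $P^*$ has no non-zero finite $\Lambda$-submodule, Lemma \ref{image}(1) and (2) give $H^0(K,P^*)=0$. So restriction from $\Q$ to $K$ is injective on $H^1(\Q,P^*)$. By Lemma \ref{image}(4), the group $H_0:=H^1(\cG,P^*)$ embeds in $H^2(\cG,\T^*)$. Hence $H_0$ is finite and killed by $1+\theta$, and so
\begin{equation}\label{cores}
\cores_{K/\Q}(H_0)=0.
\end{equation}

\emph{Step 1: an everywhere locally trivial class in $H^1(\Q,P^*)$ is zero.} By Chebotarev's theorem, its restriction $\xi$ to $K$ lies in $H_0$. Choose $x\in\m$ prime to $D$ with $xH_0=0$. Then $\xi$ is the coboundary of an element $y\in H^0(K,P^*/x)$.

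Let $g\in G_K$ vary in a coset of $G_{\Omega_0}$ on which $\kappa\neq0$. The trace of $\rho(g)$ takes infinitely many values. The corresponding elements $\det(g-1\,|\,\T^*)$ are prime to $p$ and pairwise coprime, so one of them is prime to $D$. This is an open condition on $g$. Hence there is a prime $w$ of $K$ with $H^0(K_w,P^*)=0$. Triviality of $\xi$ at $w$ forces $y=0$.

\emph{Step 2: $c=Dc'$ for some $c'\in H^1(\Q,\A)$.} For $v\neq p$ the class $c$ vanishes in $H^1(\Q_v,A)$, and we put $c_v^\flat:=0$. By Lemma \ref{local}, its localization at $p$ is $Dc_p^\flat$ with $c_p^\flat\in\cF_\p$. So the coboundary of $c$ in $H^2(\Q,P)$ is locally trivial. By Poitou--Tate duality for the $P_a$, the group of locally trivial classes in $H^2(\Q,P)$ is dual to the group considered in Step 1. It is therefore zero.

\emph{Step 3: correction of $c'$.} Let $\Sigma_0$ be a finite set of places of $\Q$ that contains $\infty$, the primes dividing $Np$, and those where $K$ or $c'$ ramifies. For $v\in\Sigma_0$ choose $\alpha_v\in H^1(\Q_v,P)$ mapping to $c_v^\flat-c'_v$. Let $\alpha_w$ be its restriction at a place $w\,|\,v$ of $K$. For $\xi\in H^1(G_S,P^*)$ put
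\[ o(\xi):=\sum_{w|\Sigma_0}\langle\alpha_w,\xi_w\rangle=\sum_{v\in\Sigma_0}\langle\alpha_v,(\cores\xi)_v\rangle. \]
By \eqref{cores}, $o$ vanishes on $H_0$. By Lemma \ref{eta}(2) and Pontryagin duality, there are $m_i\in P$ such that
\begin{equation}\label{obstruction}
o(\xi)=\sum_i\bigl\langle m_i,\xi((\tau\eta_i)^2)\bigr\rangle.
\end{equation}

The classes $c'$ and $\alpha_v$, the elements $m_i$ and the identity $Dc'=c$ all come from $\m^{a'}$-torsion coefficients for some $a'$. The groups $H^1(G_S,P_a^*)$ are finite. For large $a$, the image of $H^1(G_S,P_a^*)$ in $H^1(G_S,P_{a'}^*)$ therefore equals that of $H^1(G_S,P^*)$. For such an $a$, formula \eqref{obstruction} holds for all $\xi\in H^1(G_S,P_a^*)$. Choose $\cN$ acting trivially on $P_a$ and $P_a^*$ and killing all these $\xi$.

Let the $\ell_i\notin\Sigma_0$ be $\cN$-admissible. Choose $\alpha_{\ell_i}\in H^1(K_{\ell_i},P_a)$ whose pairing with an unramified class $\xi$ is $-\langle m_i,\xi(\Fr_i^2)\rangle$. By \eqref{obstruction}, the family of all the $\alpha_w$ and $\alpha_{\ell_i}$ is orthogonal to $H^1(G_S,P_a^*)$. Poitou--Tate duality gives a class $\alpha\in H^1(K,P_a)$ that equals $\alpha_w$ at $w\in S$, agrees with the other members of the family up to unramified classes, and is unramified elsewhere.

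Then $c'+\alpha$ is unramified outside $\Sigma$. Its images at $\p$ and $\bar\p$ are $c_p^\flat$ and its conjugate. So $c'+\alpha\in\Sel_\Sigma(a)$, and $D(c'+\alpha)=c$.
\end{proof}

\section{Derivative classes in a cyclic extension}

In this section we prove that, for a suitable perturbation, a multiple of $\Sel_\Sigma(a)$ by an element of bounded order consists of Kummer classes over $L$.

\subsection{Independence of monomials}

\begin{lemma}\label{monomials}
Let $1\leq a\leq\nu$ and put $x_i:=p^{3^i\nu}$. There are integers $j_0\leq\dots\leq j_r$, with $j_0$ as large as we wish, and $b\geq a$, such that the following holds with $u_i:=\omega_{j_i}$. If $r'\leq r$ and $c_\epsilon\in\Lambda$ satisfy
\[ \sum_{\epsilon\in\{0,1,2\}^{r'+1}}c_\epsilon\prod_{i=0}^{r'}x_i^{2-\epsilon_i}u_i^{\epsilon_i}\in\m^b, \]
then all $c_\epsilon$ lie in $\m^a$.
\end{lemma}

\begin{proof}
Let $(*_i)$ be the assertion that if such a sum in the pairs of index less than $i$ lies in $(x_i)$, then its coefficients lie in $\m^a$. The assertion $(*_0)$ is clear. The tuples of coefficients not all in $\m^a$ form a compact set. So $(*_i)$ implies the same assertion with $(x_i)+\m^{b_i}$ in place of $(x_i)$, for some $b_i$. Choose any $j_i\geq b_i$, with $j_i\geq j_{i-1}$ if $i>0$.

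To prove $(*_{i+1})$, write $x=x_i$ and $u=u_i$. Suppose that
\[ C_0x^2+C_1xu+C_2u^2=C_3x^3, \]
where $C_0,C_1,C_2$ are sums in the earlier pairs. Since $x$ and $u$ are coprime, we find successively that $C_2=xC_2'$, that $C_1+C_2'u=xC_1'$, and that $C_0+C_1'u=C_3x$. So $C_0,C_1,C_2\in(x,u)\subset(x_i)+\m^{b_i}$, and their coefficients lie in $\m^a$. Finally take $b\geq\max(a,b_1,\dots,b_{r+1})$.
\end{proof}

\subsection{Construction of the classes}\label{classes-subsec}

Take $a,x_i,j_i,u_i,b$ as in Lemma \ref{monomials}, with
\[ j_0-e>a+v_p(x_0\cdots x_r)+\ord\cL. \]
Take $M\geq b$ so large that Proposition \ref{supply} applies to $(j_0,\dots,j_r)$ with $n=v_p(x_0\cdots x_r)$, and to $(j_0)$ with $n=v_p(x_0)$. Consider a perturbation with these parameters such that $a_{\ell_i}\in x_i\Z_p^\times$, and put
\[ F_i:=(a_{\ell_i}/x_i)\rho(\Fr_i)\in\GL_2(\Z_p). \]
Let $Z_\psi$ be the module of normalized cocycles $G_\Sigma\to\A_\psi$. Let $\cZ\subset Z_\psi[\m^a]$ be the submodule of those whose class in $H^1(K,\A_\psi)$ is Kummer.

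\begin{proposition}\label{derivative}
There are matrices $B_i\in\Mat_{2\times d}(\Lambda)$ and $R_{ik}\in\Mat_2(\Lambda)$ such that
\begin{equation}\label{linking}
fz(\Fr_i^2)=B_i\lambda(z)+\sum_kR_{ik}z(t_k)
\end{equation}
for all $z\in Z_\psi[\m^a]$ with $\lambda(z)\in\D^d$. Moreover, $\cZ$ contains the following cocycles, each depending $\Lambda$-linearly on $\varphi\in\D^d[\m^a]$:
\begin{enumerate}
\item a cocycle $z$ with $\lambda(z)=f^{2r+3}\varphi$ and $z(t_k)=0$ for all $k$;
\item for each $i$, a cocycle $z$ with $z(t_i)=f^{2r+2}F_i^{-1}B_i\varphi$ and $z(t_k)=0$ for $k\neq i$;
\item for each $i\geq1$, a cocycle $z$ with $z(t_k)=0$ for $k\neq0,i$ and
\[ z(t_i)=f^{2r+1}F_i^{-1}\bigl(R_{i0}F_0^{-1}B_0-\tr(F_0^{-1}R_{00})B_i\bigr)\varphi. \]
\end{enumerate}
The same holds, with $r$ replaced by $0$, for the perturbation formed by $\ell_0$ and $j_0$ alone.
\end{proposition}

\begin{proof}
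For $z\in Z_\psi$ put $\partial z:=(\lambda(z),z(t_0),\dots,z(t_r))$, and let $Y_\psi:=\ker\partial$. By \eqref{ident} we have $Y_\psi[\m^a]=Y[\m^a]$. So the Fitting ideals of the duals of $Y_\psi$ and $Y$ agree modulo $\m^a$, and some $\tilde f\equiv f\pmod{\m^a}$ kills $Y_\psi$. The map $z\mapsto\tilde fz(\Fr_i^2)$ factors through $\partial$. Since $\D$ is injective, it is given by a matrix over $\Lambda$. This proves \eqref{linking}, and shows that with $\tilde f$ in place of $f$ it holds for all $z\in Z_\psi$ with $\lambda(z)\in\D^d$.

Let $\varphi'\in\D^d[\m^b]$. Proposition \ref{supply} gives $z\in Z_\psi$ with values in $\A_\psi[\Phi_J]$, with Kummer class, and with $\lambda(z)=\varphi'$. Put $q:=\ell_i^2$. The cocycle $z$ vanishes on wild inertia at $\ell_i$, and the tame relation $\Fr_i^2t_i=t_i^q\Fr_i^2$ gives
\[ \bigl(\Fr_i^2-(1+t_i+\dots+t_i^{q-1})\bigr)z(t_i)=(t_i^q-1)z(\Fr_i^2). \]
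Here $t_i$ acts as $1+u_i$, and $t_i^{q-1}$ acts trivially. Since $J$ lies beyond $j_i$, the element $u_i$ is not a zero divisor in $\Lambda/\Phi_J$. Hence $1+t_i+\dots+t_i^{q-2}$ acts as zero, and the relation becomes
\[ X_iz(t_i)=u_iz(\Fr_i^2),\qquad X_i:=\rho(\Fr_i)^2-1=x_iF_i-(\ell_i+1). \]

Let $X$ and $u$ be the block diagonal matrices with blocks $X_i$ and $u_i\cdot1_2$. Put $R:=(R_{ik})$ and let $B$ be the column of the $B_i$. Multiplying the last relation by $\tilde f$ gives
\[ (\tilde fX-uR)\,(z(t_k))_k=uB\varphi'. \]
With $\Delta:=\det(\tilde fX-uR)$, Cramer's rule yields
\[ \partial(\Delta z)=\bigl(\Delta,\ \mathrm{adj}(\tilde fX-uR)\,uB\bigr)\varphi'. \]
Since $\ell_i+1$ kills $\varphi'$, we may replace $X_i$ by $x_iF_i$ on the right. The entries there are, up to sign, maximal minors of a matrix with two rows linear in $(x_i,u_i)$ for each $i$. Expanding them as polynomials in the $x_i$ and $u_i$, we get
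\[ \partial(\Delta z)=\sum_\epsilon C_\epsilon\Bigl(\prod_ix_i^{2-\epsilon_i}u_i^{\epsilon_i}\Bigr)\varphi' \]
with matrices $C_\epsilon$ over $\Lambda$ that do not depend on $\varphi'$.

By Lemma \ref{monomials} and duality, the tuple $\bigl(\prod_ix_i^{2-\epsilon_i}u_i^{\epsilon_i}\varphi'\bigr)_\epsilon$ can be made equal to any tuple of elements of $\D^d[\m^a]$. So for every $\epsilon$ and every $\varphi\in\D^d[\m^a]$ there is $z'\in Z_\psi$ with Kummer class and $\partial z'=C_\epsilon\varphi$. Then $\m^az'\subset Y_\psi$, so $\tilde fz'\in\cZ$. This cocycle depends only on $\varphi$, linearly, and $\partial(\tilde fz')=fC_\epsilon\varphi$.

It remains to compute three coefficients. Treat $\tilde f$ and $w_i:=u_i/x_i$ as indeterminates, and discard the factor $\prod x_i^2\det F_i$. Then $\Delta$ becomes
\[ \tilde f^{2r+2}\Bigl(1-\tilde f^{-1}\sum_kw_k\tr(F_k^{-1}R_{kk})+\cdots\Bigr), \]
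and the $i$-th block of $(\tilde fX-uR)^{-1}uB$ is
\[ w_iF_i^{-1}\Bigl(\tilde f^{-1}B_i+\tilde f^{-2}\sum_kw_kR_{ik}F_k^{-1}B_k+\cdots\Bigr). \]
The coefficients of $1$, $w_i$ and $w_0w_i$ give (1), (2) and (3), respectively.
\end{proof}

\subsection{Splitting the relaxed Selmer group}

When $d=1$, the ramification that can occur at a single prime is restricted by reciprocity. Put
\[ \bs^\tau(\sigma):=\rho(\tau)\bs(\tau\sigma\tau), \]
which for $d=1$ is a cocycle $G_S\to\T^*$. It satisfies $\bs^\tau((\tau\eta_0)^2)=\rho(\tau)\beta_0$.

\begin{lemma}\label{dual}
If $d=1$, there is a non-zero $f_1\in\Lambda$ such that the class of $f_1\bs^\tau$ lies in $U_v$ for $v\,|\,p$ and vanishes at the other $v\in S$.
\end{lemma}

\begin{proof}
For $v\in S$ with $v\nmid p$, the module $H^1(K_v,\T^*)$ is torsion. Let $v\,|\,p$. Let $\bs^-$ be the projection of $\bs|_{G_{K_v}}$ to $T^-\otimes\Lambda\simeq\Lambda$, on which $G_{K_v}$ acts by a non-trivial character $\chi$. Every $\bs\varphi$ is Kummer, so every $\bs^-\varphi$ is a coboundary. It follows that
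\[ (\chi(g)-1)\bs^-(\sigma)=(\chi(\sigma)-1)\bs^-(g) \]
for all $g,\sigma\in G_{K_v}$. So the class of $\bs^-$ is torsion. Now conjugate by $\tau$.
\end{proof}

\begin{theorem}\label{splitting}
There is a constant $C$ with the following property. For every large $a$ and every $\cN$, there are a perturbation with $\cN$-admissible primes $\ell_i>a$ and $j_0-e\geq a$, and an element $D\in\Lambda$ with $\ord D\leq C$, such that $D\cdot\Sel_\Sigma(a)$ maps to Kummer classes in $H^1(K,\A_\psi)$.
\end{theorem}

\begin{proof}
In this proof ``bounded'' means bounded independently of $a$ and $\cN$. Shrink $\cN$ so that it acts trivially on $\T/\m^a$ and $T/p^a$, and so that $\bs\equiv0\pmod{\m^a}$ on $\cN$.

\emph{Step 1: choice of the primes.} In an eigenbasis for $\tau$, the trace of $\rho(\tau)\mathrm{diag}(y,y^{-1})$ is $y-y^{-1}$. By Lemma \ref{image}(1), for large $\nu$ there are therefore $g_i\in G_\Q$ that map into $\tau\eta_i\cN$, agree with $\tau$ on $\Omega_0$, and satisfy $\tr\rho(g_i)\in x_i\Z_p^\times$. Choose $j_i$, $b$ and $M$ as in \S\ref{classes-subsec}. If $\Fr_i$ is close enough to $g_i$ in $\Gal(K_S/\Q)$, then $\ell_i$ satisfies Definition \ref{pert} and $a_{\ell_i}\in x_i\Z_p^\times$. Such primes exist by Chebotarev's theorem. For any such choice, applying \eqref{linking} to $\bs\varphi$ gives
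\begin{equation}\label{B}
fB_i\equiv f\beta_i\pmod{\m^a}.
\end{equation}
So we may replace the $B_i$ by the $\beta_i$ in parts (2) and (3) of Proposition \ref{derivative}.

If $d=2$, any such choice will do. Suppose that $d=1$, and choose $\ell_0$ first. Proposition \ref{derivative}(2), applied to $\ell_0$ alone, gives a normalized cocycle $\bt:G_{S\cup\{\ell_0\}}\to\T/\m^a$ with $\bt(t_0)=f^2F_0^{-1}\beta_0$ and $\lambda(\bt\varphi)\in\D^d$ for $\varphi\in\D[\m^a]$. Modulo $\m^a$, the vector $F_0^{-1}\beta_0$ is a unit multiple of $\rho(\tau)\beta_0$.

Let $i\geq1$. By Lemma \ref{image}(3), the operators $\sigma-\tau\sigma\tau$ span $\End(\V)$. So there is $\sigma\in G_K$, independent of $a$ and $\cN$, with
\[ \det\bigl(\beta_i,(\sigma-\tau\sigma\tau)\rho(\tau)\beta_0\bigr)\neq0. \]
Put $t:=\sigma t_0\sigma^{-1}$, which is trivial on $K_S$. We have $(g_it)^2=g_i^2\cdot g_i^{-1}tg_i\cdot t$. The middle factor is the conjugate of $\Fr_0t_0\Fr_0^{-1}$ by $g_i^{-1}\sigma\Fr_0^{-1}$, and the latter element acts on $\T/\m^a$ as $\tau\sigma\tau$. Also $\bt(\Fr_0t_0\Fr_0^{-1})=\ell_0\bt(t_0)=-\bt(t_0)$. Therefore
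\[ \bt\bigl((g_it)^2\bigr)-\bt(g_i^2)=(\sigma-\tau\sigma\tau)\bt(t_0). \]
Taking $\Fr_i$ close in $G_\Q$ to a suitable one of $g_i$ and $g_it$, we ensure that $\det(\beta_i,\bt(\Fr_i^2))$ has bounded order.

Now apply \eqref{linking}, for the full perturbation, to $\bt\varphi$. With \eqref{B} we obtain
\[ f^2\det\bigl(\beta_i,\bt(\Fr_i^2)\bigr)\equiv f^3\Delta_i\pmod{\m^a},\qquad\Delta_i:=\det\bigl(\beta_i,R_{i0}F_0^{-1}\beta_0\bigr). \]
Since $a$ is large, $\Delta_i$ has bounded order.

\emph{Step 2: removing the ramification.} Let $\mathcal S\subset Z_\psi[\m^a]$ consist of the cocycles whose classes map into $\cE_v$ for $v\,|\,p$. By \eqref{ident}, $\mathcal S$ contains $\cZ$. After multiplication by $\det(\rho(g_0)-1)$, every class in $\Sel_\Sigma(a)$ has a representative in $\mathcal S$. It suffices to show that an element of bounded order kills $\mathcal S/\cZ$. Let $z\in\mathcal S$. Below we multiply $z$ by elements of bounded order, independent of $z$, and subtract elements of $\cZ$.

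If $d=2$, multiply by $f^{2r+2}\prod_i\det\beta_i$. By Proposition \ref{derivative}(2), we may then assume that all $z(t_i)$ vanish.

If $d=1$ and $i\geq1$, the values at $t_i$ of the cocycles in parts (2) and (3) generate a module containing $f^{2r+2}\Delta_i\A[\m^a]$. After multiplying by $f^{2r+2}\prod_{i\geq1}\Delta_i$, we may therefore assume that $z(t_i)=0$ for $i\geq1$. Now apply global reciprocity to $xz$ and $f_1\bs^\tau$, for all $x\in\Lambda$. By Lemma \ref{dual}, only $\ell_0$ contributes. We find
\[ f_1\det\bigl(z(t_0),\rho(\tau)\beta_0\bigr)=0\quad\text{in }\D. \]
Let $f_2$ be a non-zero coordinate of $\rho(\tau)\beta_0$. Then $f_1f_2z(t_0)\in\rho(\tau)\beta_0\D[\m^a]$. After multiplying by $f^{2r+2}f_1f_2$, part (2) lets us assume that $z(t_0)=0$ too.

\emph{Step 3: conclusion.} Now all $z(t_i)$ vanish, and $\lambda(z)\in\D^d[\m^a]$ by \eqref{lambda}. By part (1), $f^{2r+3}z$ differs from an element of $\cZ$ by an element of $Y$. Since $fY=0$, we get $f^{2r+4}z\in\cZ$.
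\end{proof}

\section{Proof of Theorem \ref{main} and a conjecture}

In this last section we combine Proposition \ref{divisible} with Theorem \ref{splitting}, and then discuss the hypotheses.

\subsection{Proof of Theorem \ref{main}}\label{proof-subsec}

A compositum of cyclic extensions of coprime degrees is cyclic, and a compositum of ring class fields lies in a ring class field. So we may assume that $\mathcal C$ is killed by $p^s$ for a prime $p$ dividing $\#\mathcal C$. Lift its elements to Selmer classes $c\in H^1(\Q,E[p^s])$.

Choose decreasing subgroups $\cN_a$ that form a basis of neighbourhoods of $1$ in $\Gal(K_S/\Q)$. For each large $a$, apply Theorem \ref{splitting} to $(a,\cN_a)$. We obtain a perturbation, with set of primes $\Sigma_a$ and field $L_a$, and an element $D_a\in\Lambda$ with $\ord D_a\leq C$. Since $\Lambda$ is compact, a subsequence of the $D_a$ converges to some $D$. We have $\ord D\leq C$, so $D\neq0$.

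Apply Proposition \ref{divisible} to this $D$ and to each of the finitely many classes $c$. There is $a'$ such that, for all large $a$, each $c$ equals $Dc'$ with $c'\in\Sel_{\Sigma_a}(a')$. Take $a\geq a'$ in the subsequence so large that also $D_a\equiv D\pmod{\m^{a'}}$. Then $c=D_ac'$. By Theorem \ref{splitting}, the restriction of $c$ to $H^1(L_a,A)$ lies in $E(L_a)\otimes\Q_p/\Z_p$. Its image in $H^1(L_a,E)$ is therefore zero.

Thus $L_a$ splits every element of $\mathcal C$. It is cyclic of $p$-power degree over $K$ and lies in a ring class field. \qed

\subsection{A conjecture}

\begin{remark}\label{sharp}
Corollary \ref{cor} fails without the local hypothesis, for every $E$ as above. Choose $p\geq5$ such that $\rho$ is surjective modulo $p$. Choose a good prime $q\neq p$ with $p\,|\,\#E(\mathbb F_q)$ and $q\not\equiv\pm1\pmod p$. By local duality $H^1(\Q_q,E)[p]\neq0$. Since $H^1(\GL_2(\mathbb F_p),E[p])=0$, Poitou--Tate duality shows that $H^1(\Q,E[p])\to H^1(\Q_q,E[p])$ is surjective. So there is a torsor of period $p$ that is non-trivial at $q$.

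By \cite{LT}, every field splitting this torsor has ramification indices divisible by $p$ above $q$. In a dihedral field, Frobenius would act on a subgroup of order $p$ of inertia both by $q$ and by $\pm1$. This is impossible.
\end{remark}

The absence of complex multiplication enters through Lemma \ref{image}. Its essential use is in Step 1 of the proof of Theorem \ref{splitting}, where we need primes whose Frobenius is close to complex conjugation and for which $a_\ell\neq0$. For a curve with complex multiplication, $a_\ell$ vanishes at all such primes. This seems to be a limitation of the method, and we propose

\begin{conjecture}\label{conj}
Every curve of genus one over $\Q$ with points everywhere locally has a point over a dihedral extension of $\Q$.
\end{conjecture}

By Corollary \ref{cor}, Conjecture \ref{conj} holds unless the Jacobian has one of the thirteen rational $j$-invariants with complex multiplication.

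\begin{thebibliography}{99}

\bibitem{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem{Be} M.~Bertolini, \emph{Selmer groups and Heegner points in anticyclotomic $\Z_p$-extensions}, Compos. Math. \textbf{99} (1995), 153--182.

\bibitem{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013), 1033--1148.

\bibitem{CH} F.~Castella and M.-L.~Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. \textbf{370} (2018), 567--628.

\bibitem{CW} M.~\c Ciperiani and A.~Wiles, \emph{Solvable points on genus one curves}, Duke Math. J. \textbf{142} (2008), 381--464.

\bibitem{Cl} P.~L.~Clark, \emph{Abelian points on algebraic curves}, arXiv:math/0604263.

\bibitem{CG} J.~Coates and R.~Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. \textbf{124} (1996), 129--174.

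\bibitem{CV} C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser., vol. 320, Cambridge Univ. Press, 2007, pp. 121--186.

\bibitem{Ho} B.~Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. \textbf{140} (2004), 1439--1472.

\bibitem{Ka} N.~M.~Katz, \emph{Serre--Tate local moduli}, Surfaces alg\'ebriques, Lecture Notes in Math., vol. 868, Springer, 1981, pp. 138--202.

\bibitem{KM} N.~M.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud., vol. 108, Princeton Univ. Press, 1985.

\bibitem{Ki} C.-H.~Kim, \emph{On the arithmetic of Tate--Shafarevich groups via Kolyvagin's conjecture}, arXiv:2609.15328.

\bibitem{Ko} V.~A.~Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift, Vol. II, Progr. Math., vol. 87, Birkh\"auser, 1990, pp. 435--483.

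\bibitem{KN} D.~Kriz and A.~C.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

\bibitem{LT} S.~Lang and J.~Tate, \emph{Principal homogeneous spaces over abelian varieties}, Amer. J. Math. \textbf{80} (1958), 659--684.

\bibitem{Ne} J.~Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser., vol. 320, Cambridge Univ. Press, 2007, pp. 471--547.

\bibitem{Se} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem{Sk} C.~Skinner, \emph{A converse to a theorem of Gross, Zagier, and Kolyvagin}, Ann. of Math. (2) \textbf{191} (2020), 329--354.

\end{thebibliography}
\end{document}
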